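# Quadratic forms in seven prime variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hardy–Littlewood asymptotic formula for the prime solutions of every integral quadratic equation whose quadratic part has rank at least 7. The formula was known for forms of rank at least 9 (Zhao), for generic forms in 8 variables (Green), and for some special classes. The proof rests on an elementary minor arc estimate that holds for arbitrary bounded weights.

## 1. Introduction

Let $A$ be a symmetric integer $n\times n$ matrix with even diagonal, let $b\in\mathbb Z^n$, and put
$$Q(x)=\tfrac12x^TAx,\qquad P(x)=Q(x)+b\cdot x .$$
Every quadratic equation with integer coefficients has the form $P(x)=t$. Its solutions in primes are expected to obey the Hardy–Littlewood formula whenever $\operatorname{rank}A\ge5$.

### Previous results

The following results all concern the case $b=0$. The *off-diagonal rank* of $A$, as defined by Keil [Ke], is the largest rank of a submatrix containing no diagonal entry.

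- Hua [H1] treated diagonal forms in 5 variables.
- Liu [Li] treated generic forms in 10 variables.
- Zhao [Z] treated all forms of rank at least 9.
- Green [Gr] treated generic forms in 8 variables, using the Weil representation of $\mathrm{Sp}_8(\mathbb Z/q\mathbb Z)$.
- Dobrowolski [D] treated forms of off-diagonal rank 1 and rank at least 6, and forms of off-diagonal rank 2 and rank at least 8.
- Kowalska [Ko] treated nonsingular forms in 8 variables of off-diagonal rank 3.
- Pei, Tan, Zhang and Zhao [PTZZ] relaxed Green's hypothesis, admitting certain forms of rank 7 in 8 variables. They still require an invertible $4\times4$ off-diagonal block and a condition of distinct eigenvalues.

To my knowledge, the problem was open for generic forms in 7 variables, and also for unrestricted nonsingular forms in 8 variables.

### New results

Write $[N]=\{1,\dots,N\}$, $L=\log N$ and $e(x)=e^{2\pi ix}$, where $N\ge3$. Define
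$$T(q,a)=\frac1{\varphi(q)^n}\sum_{x\in((\mathbb Z/q\mathbb Z)^\times)^n}e\Big(\frac{aP(x)}q\Big),\qquad 
\mathfrak S(t)=\sum_{q\ge1}\ \sum_{a\in(\mathbb Z/q\mathbb Z)^\times}T(q,a)\,e\Big(-\frac{at}q\Big),$$
$$\mathcal I(\lambda)=\int_{[0,1]^n}e(\lambda Q(x))\,dx,\qquad \mathfrak J(\tau)=\int_{\mathbb R}\mathcal I(\lambda)e(-\lambda\tau)\,d\lambda .$$

**Theorem 1.** *Suppose that $\operatorname{rank}A\ge7$. Then $\mathfrak S$ and $\mathfrak J$ converge absolutely. For every $K>0$, uniformly in $t\in\mathbb Z$,*
$$\sum_{\substack{x\in[N]^n\\P(x)=t}}\Lambda(x_1)\cdots\Lambda(x_n)=\mathfrak S(t)\,\mathfrak J(t/N^2)\,N^{n-2}+O_{P,K}\big(N^{n-2}L^{-K}\big).$$
*The same holds with the von Mangoldt function $\Lambda$ restricted to primes.*

Call $t$ *admissible* if $Q(x)=t$ has a solution in $(\mathbb Z_p^\times)^n$ for every prime $p$.

**Corollary 2.** *Let $Q$ be nonsingular, with $n\ge7$.*

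*(a) If $t$ is admissible and $Q$ has a zero in $(0,\infty)^n$, then the points with prime coordinates are Zariski dense in the quadric $Q(x)=t$.*

*(b) If $Q$ is positive definite, then every sufficiently large admissible $t$ equals $Q(p_1,\dots,p_n)$ for some primes $p_1,\dots,p_n$.*

To state the main estimate, let $\|\cdot\|$ denote the distance to the nearest integer. For $\alpha\in\mathbb T=\mathbb R/\mathbb Z$ put
$$h(\alpha)=\min_{q\ge1}\max\big(q,\,N^2\|q\alpha\|\big),\qquad \mathfrak m(R)=\{\alpha\in\mathbb T:h(\alpha)>R\}.$$
The sets $\mathfrak m(R)$ are the usual minor arcs. Given functions $g_j:\mathbb Z\to\mathbb C$ supported on $[N]$, let
$$S(\alpha)=\sum_{x\in\mathbb Z^n}g_1(x_1)\cdots g_n(x_n)\,e(\alpha P(x)).$$

**Theorem 3.** *Suppose that $A$ is nonsingular and not diagonal, that $n\ge7$, and that $|g_j|\le1$ for all $j$. Then for all $R\ge1$,*
$$\int_{\mathfrak m(R)}|S(\alpha)|\,d\alpha\ll_A N^{n-2}R^{-1/336}L .$$
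*The implied constant is independent of $b$. If $n\ge8$, the exponent $1/336$ may be replaced by $1/2$.*

### The method

The starting point is Keil's work [Ke] on a Roth-type theorem for translation invariant quadratic forms. He separates two cases. An off-diagonal block of large rank gives a pointwise bilinear estimate, as in [Li]. If the off-diagonal rank is small, one fixes the values of the few linear forms through which the variables interact, and then uses mean value estimates.

We apply both arguments to the same block (Lemma 7), choosing the block to be unbalanced. A split into $3$ and $n-3$ variables proves Theorem 3 for $n\ge8$. It also does so for $n=7$, unless every $3\times4$ off-diagonal block has full rank. In that last case, which is the generic one, a split into $2$ and $5$ variables misses the goal by a power of $\log N$. Section 4 obtains the extra saving by differencing along multiples of an auxiliary prime.

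Several tools are borrowed. The count in Lemma 8 is of the kind used by Zhao [Z, §5]. The differencing is a variant of Heath-Brown's $q$-analogue of van der Corput's method [HB]. Selecting a large Fourier coefficient of each multiplicative derivative is an idea of Gowers [Go].

In Sections 2–4, implied constants depend at most on $A$. For vectors, $|\cdot|$ is the supremum norm.

## 2. Preliminaries

Dirichlet's theorem gives $1\le h(\alpha)\le N$. The set $\{h\le X\}$ has measure at most $2X^2/N^2$, so a dyadic decomposition gives
$$\int_{\mathbb T}h(\alpha)^{-2}\,d\alpha\ll N^{-2}L. \tag{1}$$
Directly from the definition,
$$h(\alpha)\le r\,h(r\alpha)\qquad(r\in\mathbb N). \tag{2}$$

We use the large sieve inequality [IK, Theorem 7.7]. If $\Xi\subset\mathbb T$ is $1/N$-separated and $f$ is supported on $M$ consecutive integers, then
$$\sum_{\xi\in\Xi}\Big|\sum_xf(x)e(\xi x)\Big|^2\le(M+N)\sum_x|f(x)|^2. \tag{3}$$

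The next three lemmas are standard. The first goes back to Vinogradov.

**Lemma 4.** *Let $M\in\mathbb N$, $16/M\le\delta\le1$ and $0<\varepsilon\le\delta/8$. Suppose that $\|m\psi+\psi_0\|\le\varepsilon$ for at least $\delta M$ values $m\in[M]$. Then there is a positive integer $q\le8/\delta$ with $\|q\psi\|\le32\varepsilon/(\delta M)$.*

*Proof.* Write $\psi=a/q+\lambda$ with $(a,q)=1$, $q\le M$ and $|\lambda|\le1/(qM)$. The numbers $m\lambda$ lie in an interval of length $1/q$. Hence the relevant $m$ occupy at most $2\varepsilon q+2$ classes modulo $q$. Each class has at most $2M/q$ elements in $[M]$. Thus $\delta\le4\varepsilon+4/q$, which gives $q\le8/\delta$.

It follows that there are at most four classes. Within one class, the relevant numbers $m\lambda$ lie in at most two intervals of length $2\varepsilon$. If $\lambda\neq0$, we obtain
$$\delta M\le8\Big(\frac{2\varepsilon}{q|\lambda|}+1\Big).$$
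Since $\delta M\ge16$, this gives $q|\lambda|\le32\varepsilon/(\delta M)$. ∎

**Lemma 5.** *For a fixed integer $C\ge1$, the matrix $(e(\alpha uu'))_{|u|,|u'|\le CN}$ has $\ell^2$ operator norm $O_C(Nh(\alpha)^{-1/2})$.*

*Proof.* Let
$$D=\max_{\xi\in\mathbb T}\#\{|u|\le CN:\|\alpha u-\xi\|\le1/N\}.$$
If $D\ge24C$, apply Lemma 4 with $M=2CN+1$, $\delta=D/M$ and $\varepsilon=1/N$. It gives $h(\alpha)\ll_C N/D$. This bound also holds when $D<24C$, because $h(\alpha)\le N$.

The points $\alpha u$ can be split greedily into $D$ families, each $1/N$-separated. By (3), the square of the operator norm is $\ll_C DN\ll_C N^2/h(\alpha)$. ∎

For a nonzero vector $c\in\mathbb Z^s$ put $\gamma(c)=\gcd(c)/|c|$.

**Lemma 6.** *Let $s\in\{2,3\}$.*

*(a) For $X\ge2$, we have $\sum_{c\in\mathbb Z^s,\ 0<|c|\le X}\gamma(c)^{s-1}\ll X\log X$.*

*(b) If $c\in\mathbb Z^2$ and $0<|c|\ll N$, then for any $m$ the equation $c\cdot z=m$ has $O(N\gamma(c))$ solutions $z\in[N]^2$.*

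*(c) If $c\in\mathbb Z^s\setminus\{0\}$, $2\varepsilon|c|<1$, and $\|\beta c_j\|\le\varepsilon$ for all $j$, then $\|\gcd(c)\beta\|\le\varepsilon\gamma(c)$.*

*Proof.* Write $c=Dc'$ with $D=\gcd(c)$, so that $\gamma(c)=1/|c'|$.

(a) The sum is at most $\sum_{0<|c'|\le X}X|c'|^{-s}\ll X\log X$.

(b) There are at most $1+N/|c'|$ solutions.

(c) Write $\beta c_j=m_j+\varepsilon_j$ with $m_j\in\mathbb Z$ and $|\varepsilon_j|\le\varepsilon$. The integers $m_ic_j-m_jc_i$ have modulus less than 1, so they vanish. Hence $m=ac'$ for some integer $a$, and $|D\beta-a|\,|c'|\le\varepsilon$. ∎

## 3. Splitting the variables

In this section and the next, $A$ is nonsingular and $|g_j|\le1$.

For $J\subseteq[n]$, regard $\mathbb Z^J$ as a coordinate sublattice of $\mathbb Z^n$. Let $k(J)$ be the rank of the block $A_{J^c,J}$, so that $k(J)=k(J^c)$. The kernel of this block is the lattice
$$V_J=\{v\in\mathbb Z^J:Av\in\mathbb Z^J\},\qquad\text{of rank }\ d(J)=|J|-k(J).$$
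Put $g_J(z)=\prod_{j\in J}g_j(z_j)$. For $\sigma\subseteq\mathbb Z^J$ define
$$G_\sigma(\alpha)=\sum_{z\in\sigma}g_J(z)e(\alpha P(z)),$$
and set
$$\Psi_J(\alpha)=N^{-|J|-d(J)}\sum_{\sigma\in\mathbb Z^J/V_J}|G_\sigma(\alpha)|^2 .$$

**Lemma 7.** *If $[n]=I\sqcup J$ and $k=k(I)$, then*
$$|S(\alpha)|\ll N^nh(\alpha)^{-k/2}\,\Psi_I(\alpha)^{1/2}\,\Psi_J(\alpha)^{1/2}.$$

*Proof.* Factor $A_{I,J}=E^TF$, where $E$ and $F$ are integer matrices with $k$ rows. For instance, let the rows of $F$ be a basis of the lattice generated by the rows of $A_{I,J}$. Both matrices have rank $k$. So the kernels of $E:\mathbb Z^I\to\mathbb Z^k$ and $F:\mathbb Z^J\to\mathbb Z^k$ are $V_I$ and $V_J$.

For $y\in\mathbb Z^I$ and $z\in\mathbb Z^J$ we have $P(y+z)=P(y)+P(z)+Ey\cdot Fz$. Therefore
$$S(\alpha)=\sum_{\substack{u,u'\in\mathbb Z^k\\|u|,|u'|\le CN}}G_{E^{-1}(u)}(\alpha)\,G_{F^{-1}(u')}(\alpha)\,e(\alpha u\cdot u')$$
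for some $C=C(A)$. The matrix $(e(\alpha u\cdot u'))$ is the $k$th tensor power of the matrix in Lemma 5. Hence
$$|S|^2\ll(N^2/h)^k\,N^{n+d(I)+d(J)}\,\Psi_I\Psi_J .$$
Finally, $d(I)+d(J)=n-2k$. ∎

**Lemma 8.** *We always have $\Psi_J\ll1$. Moreover,*
$$\int_{\mathbb T}\Psi_J\ll N^{-2}L\quad\text{if }d(J)\ge2,\qquad\qquad\int_{\mathbb T}\Psi_J^2\ll N^{-2}L\quad\text{if }d(J)\ge1 .$$

*Proof.* Write $d=d(J)$. Expanding the squares gives
$$\Psi_J(\alpha)=N^{-|J|-d}\sum_{\substack{v\in V_J\\|v|\le N}}\ \sum_{z\in[N]^J}g_J(z+v)\overline{g_J(z)}\,e\big(\alpha(P(v)+z\cdot Av)\big).$$
In particular $\Psi_J\ll1$.

Suppose $d\ge2$. By orthogonality, $N^{|J|+d}\int\Psi_J$ is at most the number of pairs $(v,z)$ in this sum with $z\cdot Av=-P(v)$. Since $A$ maps $V_J$ injectively into $\mathbb Z^J$, there are $i,j\in J$ such that $(Av)_i$ and $(Av)_j$ are independent linear forms on $V_J$. Each value $c=((Av)_i,(Av)_j)$ satisfies $|c|\ll N$ and arises from $O(N^{d-2})$ vectors $v$.

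Fix $v$ and all coordinates of $z$ except $z_i,z_j$. By Lemma 6(a),(b), the number of pairs is
$$\ll N^{d-2}N^{|J|-2}\Big(N^2+\sum_{0<|c|\ll N}N\gamma(c)\Big)\ll N^{|J|+d-2}L ,$$
where the term $N^2$ accounts for $c=0$. This proves the first integral bound.

For the second, note that $\Psi_J^2$ is the function $\Psi$ attached to the polynomial $P(x)+P(x')$ and two copies of $J$. The associated lattice $V_J\oplus V_J$ has rank $2d\ge2$, so the first bound applies. ∎

**Proposition 9.** *Suppose that $[n]=I\sqcup J$, that $k(I)\ge1$, and that*
$$k(I)+\min(d(I),2)+\min(d(J),2)\ge5. \tag{4}$$
*Then $\int_{\mathfrak m(R)}|S|\ll N^{n-2}R^{-1/2}L$.*

*Proof.* Call a function $f\ge0$ *good* if $f\ll1$ and $\int_{\mathbb T}f^4\ll N^{-2}L$. By (1), $h^{-1/2}$ is good. By Lemma 8, $\Psi_J^{1/2}$ is good if $d(J)=1$, and $\Psi_J^{1/4}$ is good if $d(J)\ge2$. The same statements hold for $I$.

Lemma 7 and (4) therefore give $|S|\ll N^nh^{-1/2}f_1f_2f_3f_4$ with each $f_i$ good. Now use $h>R$ and Hölder's inequality. ∎

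Now let $A$ be as in Theorem 3, and consider sets $I$ with $|I|=3$.

| $k(I)$ | $d(I)$ | $d(I^c)$ | (4) holds when |
|---|---|---|---|
| 1 | 2 | $n-4$ | $n\ge6$ |
| 2 | 1 | $n-5$ | $n\ge7$ |
| 3 | 0 | $n-6$ | $n\ge8$ |

Since $A$ is not diagonal, some triple has $k(I)\ge1$. This proves Theorem 3 for $n\ge8$. It also proves it for $n=7$, unless $k(I)\in\{0,3\}$ for every triple.

In that remaining case, some triple $I$ has $k(I)=3$. Let $I'$ be obtained by replacing $i\in I$ with $j\notin I$. Deleting row $i$ and column $j$ from $A_{I,I^c}$ leaves a matrix of rank at least 1, and this is a submatrix of $A_{I',I'^c}$. So $k(I')\ge1$, whence $k(I')=3$. Any triple can be reached by such replacements. It therefore remains to treat the case
$$n=7,\qquad k(I)=3\ \text{ for every }I\text{ with }|I|=3. \tag{5}$$

## 4. The generic case in seven variables

Assume (5). Then $d(I)=0$ for every triple, which means:

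> $(\ast)$ If $v\in\mathbb Q^7$ and $Av$ are supported in a common set of three indices, then $v=0$.

In particular, every pair $I$ has $d(I)=0$, so $k(I)=2$ and $d(I^c)=3$. Also $d(J')=1$ whenever $|J'|=4$.

**Lemma 10.** *There is a partition $[7]=I\sqcup J$ with $|I|=2$ such that the lattice $V=V_J$ and the linear forms $c_j(v)=(Av)_j$ on $V$, for $j\in J$, have the following properties.*

*(i) Some three of the $c_j$ are linearly independent.*

*(ii) Any four of the $c_j$ can be split into two linearly independent pairs.*

*(iii) If $i,j\in J$ are distinct and $u\in V\setminus\{0\}$ has $u_i=u_j=0$, then $(c_i(u),c_j(u))\ne(0,0)$.*

*(iv) $Q$ does not vanish identically on $V$.*

*Proof.* Let $e_1,\dots,e_7$ be the standard basis. By $(\ast)$, the vector $A^{-1}e_l$ has at most three zero coordinates outside position $l$. So for each $l$ it vanishes on at most three pairs $I$ not containing $l$. There are $21=7\cdot3$ pairs in all. Hence we can choose a pair $I$ such that $A^{-1}e_l$ vanishes on $I$ for at most one $l\in J=I^c$.

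Property (i) holds because $A$ maps $V$ injectively into $\mathbb Z^J$. Property (iii) follows from $(\ast)$. If (iv) failed, then $V$ and $AV$ would span three-dimensional subspaces of $\mathbb Q^J\cong\mathbb Q^5$ that are orthogonal for the standard dot product. This is impossible.

It remains to prove (ii). No $c_j$ is zero. Otherwise $\{v\in V:v_j=0\}$, which has rank at least 2, would lie in $V_{J\setminus\{j\}}$, which has rank 1.

Also, no three of the $c_j$ are proportional. Otherwise they would vanish on a plane in $V\otimes\mathbb Q$. Then $A$ would map this plane onto $\mathbb Qe_l+\mathbb Qe_{l'}$, where $l,l'$ are the other two elements of $J$. Both $A^{-1}e_l$ and $A^{-1}e_{l'}$ would vanish on $I$, contrary to the choice of $I$.

Four nonzero forms, no three of which are proportional, can always be split into two independent pairs. ∎

Fix this partition. Relabel the variables so that $J=\{1,\dots,5\}$ and $c_1,c_2,c_3$ are independent.

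**Proposition 11.** *For all $R\ge1$, we have $\int_{\mathfrak m(R)}\Psi_J\ll N^{-2}R^{-1/168}L$.*

This completes the proof of Theorem 3. Indeed, Lemma 7, the bound $\Psi_I\ll1$, and (1) give
$$\int_{\mathfrak m(R)}|S|\ll N^7\Big(\int_{\mathbb T}h^{-2}\Big)^{1/2}\Big(\int_{\mathfrak m(R)}\Psi_J\Big)^{1/2}\ll N^5R^{-1/336}L .$$

*Proof of Proposition 11.* By Lemma 8 we may assume that $R$ is large in terms of $A$. We may also assume $R\le N$, since otherwise $\mathfrak m(R)$ is empty. Choose a prime $r$ with $\frac12R^{1/4}\le r\le R^{1/4}$, and put
$$H=N/r,\qquad\mathcal B=\{v\in V:|v|\le H\},\qquad\mathfrak n=\mathfrak m(r^3).$$
Note that $H\ge r^3$. For $x\in\mathbb Z$ and $\xi\in\mathbb T$ define
$$a_j(x,\xi)=\frac1N\Big|\sum_{z\in\mathbb Z}g_j(z+rx)\overline{g_j(z)}\,e(\xi z)\Big|\le1,$$
and set
$$\Pi_v(\beta)=\prod_{j=1}^5a_j\big(v_j,\beta c_j(v)\big),\qquad W=\sum_{v\in\mathcal B}\int_{\mathfrak n}\Pi_v(\beta)\,d\beta .$$

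**Step 1: differencing along multiples of $r$.** Each coset $\sigma=z_0+V$ in $\mathbb Z^J$ is the union of $r^3$ cosets $\tau$ of $rV$. On each $\tau$, the polynomial $P$ is constant modulo $r$.

In terms of a basis of $V$, the function $w\mapsto P(z_0+w)$ is an integer polynomial in three variables with quadratic part $Q|_V$. By Lemma 10(iv), it has degree 2 modulo the large prime $r$. So, by the Schwartz–Zippel bound, each residue $P(\tau)\bmod r$ occurs for at most $2r^2$ cosets $\tau\subset\sigma$. Orthogonality and Cauchy–Schwarz give
$$\frac1r\sum_{l\bmod r}\Big|G_\sigma\Big(\alpha+\frac lr\Big)\Big|^2=\sum_{m\bmod r}\Big|\sum_{\substack{\tau\subset\sigma\\P(\tau)\equiv m}}G_\tau(\alpha)\Big|^2\le2r^2\sum_{\tau\subset\sigma}|G_\tau(\alpha)|^2. \tag{6}$$
Expanding the squares, we also have
$$\sum_{\tau\in\mathbb Z^J/rV}|G_\tau(\alpha)|^2=\sum_{v\in\mathcal B}e(\alpha P(rv))\sum_{z\in\mathbb Z^J}g_J(z+rv)\overline{g_J(z)}\,e(r\alpha\,z\cdot Av)\le N^5\sum_{v\in\mathcal B}\Pi_v(r\alpha).$$

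The set $U=\{\alpha:r\alpha\in\mathfrak n\}$ is invariant under translation by $1/r$, and it contains $\mathfrak m(R)$ by (2). Sum (6) over $\sigma$ and integrate over $U$. Since $\alpha\mapsto r\alpha$ preserves measure, we get
$$\int_{\mathfrak m(R)}\Psi_J\le N^{-8}\cdot2r^2N^5\,W=2N^{-2}\cdot\frac{W}{H^2/N}.$$
So it suffices to prove
$$W\ll r^{-1/42}\,\frac{H^2}N\,L. \tag{7}$$

**Step 2: degenerate differences.** Let $\mathcal B_0$ be the set of $v\in\mathcal B$ such that $c_i(v)=c_j(v)=0$ for some linearly independent pair $c_i,c_j$. It lies in a bounded number of lines, so $|\mathcal B_0|\ll H$.

If $v\ne0$, then some $c_j(v)$ is nonzero. Cauchy–Schwarz and Parseval's identity, applied to that factor, give $\int_{\mathbb T}\Pi_v\le N^{-1/2}$. Since $r^4\le N$, the contribution of $\mathcal B_0$ to $W$ is
$$\ll1+HN^{-1/2}\ll r^{-1}H^2/N. \tag{8}$$
Put $\mathcal B_1=\mathcal B\setminus\mathcal B_0$.

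**Step 3: one factor is small.** Abbreviate $a_j=a_j(v_j,\beta c_j(v))$. Let $c_i,c_j$ be independent and let $v\in\mathcal B_1$. By orthogonality, $N^4\int a_i^2a_j^2\,d\beta$ is at most the number of solutions in $[N]^4$ of
$$c_i(v)z_1+c_j(v)z_2=c_i(v)z_3+c_j(v)z_4 .$$
By Lemma 6(b), this number is $O\big(N^3\gamma(c_i(v),c_j(v))\big)$. Each value of $(c_i(v),c_j(v))$ occurs for $O(H)$ vectors $v$. So Lemma 6(a) gives
$$\sum_{v\in\mathcal B_1}\int_{\mathbb T}a_i^2a_j^2\,d\beta\ll\frac{H^2}NL .$$

Put $\eta=r^{-1/42}$. Suppose that $a_l\le\eta$ for some $l$. By Lemma 10(ii), the other four indices split into independent pairs $\{i,j\}$ and $\{i',j'\}$, and then
$$\Pi_v(\beta)\le\eta\,(a_i^2a_j^2+a_{i'}^2a_{j'}^2).$$
Hence the pairs $(v,\beta)\in\mathcal B_1\times\mathfrak n$ with some $a_l\le\eta$ contribute
$$\ll\eta\,\frac{H^2}NL. \tag{9}$$

**Step 4: all factors are large.** For each $j$ and $x$, choose a maximal $1/N$-separated subset of $\{\xi:a_j(x,\xi)>\eta\}$. By (3), it has at most $2\eta^{-2}$ elements. Listing these elements gives, for each $j$, at most $2\eta^{-2}$ functions $\theta_j:\mathbb Z\to\mathbb T$ with the following property. Whenever $a_j(x,\xi)>\eta$, one of these functions satisfies $\|\xi-\theta_j(x)\|\le1/N$.

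Fix one of the $O(\eta^{-6})$ resulting triples $(\theta_1,\theta_2,\theta_3)$, and define
$$\Omega_v=\big\{\beta\in\mathfrak n:\|\beta c_j(v)-\theta_j(v_j)\|\le1/N\ \text{ for }j=1,2,3\big\},\qquad\mathcal V=\{v\in\mathcal B_1:\Omega_v\ne\emptyset\}.$$
In Step 5 we show, for arbitrary functions $\theta_1,\theta_2,\theta_3$, that
$$|\mathcal V|\ll r^{-1/3}H^3. \tag{10}$$

Assume this for now. The map $v\mapsto c(v)=(c_1(v),c_2(v),c_3(v))$ is injective, and $0<|c(v)|\ll N/r$ on $\mathcal B_1$. If $\beta,\beta'\in\Omega_v$, then $\|(\beta-\beta')c_j(v)\|\le2/N$ for $j=1,2,3$. Since $r$ is large, Lemma 6(c) applies to $\beta-\beta'$. It shows that $\Omega_v$ has measure at most $4\gamma(c(v))/N$. By Cauchy–Schwarz, Lemma 6(a) with $s=3$, and (10),
$$\sum_{v\in\mathcal V}\operatorname{meas}\Omega_v\ll N^{-1}|\mathcal V|^{1/2}(HL)^{1/2}\ll r^{-1/6}\,\frac{H^2}NL .$$
Use $\Pi_v\le1$, sum over the triples, and add (8) and (9). This gives
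$$W\ll\big(r^{-1}+\eta+\eta^{-6}r^{-1/6}\big)\frac{H^2}NL,$$
which is (7).

**Step 5: proof of (10).** Put $\delta=r^{-1/3}$ and $M=\lceil3H\rceil$.

Fix $1\le i<j\le3$. Since $V$ has rank 3, we can choose a nonzero $u\in V$, depending only on $A,i,j$, with $u_i=u_j=0$. Define the linear form
$$\ell_{ij}=c_j(u)\,c_i-c_i(u)\,c_j$$
on $V$. It is nonzero, by Lemma 10(iii) and the independence of $c_i,c_j$.

*Claim. For all but $O(\delta H^3)$ vectors $v\in\mathcal V$, there is a positive integer $q\le8/\delta$ such that*
$$\|q\,\ell_{ij}(v)\,\beta\|\ll\frac1{\delta N}\qquad\text{for all }\beta\in\Omega_v. \tag{11}$$

To prove the claim, cover $\mathcal B$ by $O(H^2)$ progressions $\{v^0+mu:m\in[M]\}$. Those containing fewer than $\delta M$ elements of $\mathcal V$ account for $O(\delta H^3)$ elements in total. Consider any other progression.

Along it, $v_i$ and $v_j$ are constant, and hence so are $\xi_i=\theta_i(v_i)$ and $\xi_j=\theta_j(v_j)$. If $v=v^0+mu\in\mathcal V$, then eliminating $\beta$ from the conditions defining $\Omega_v$ gives
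$$\|c_j(v)\xi_i-c_i(v)\xi_j\|\le\frac{|c_i(v)|+|c_j(v)|}N\le\frac Cr$$
for some $C=C(A)$. The left side equals $\|m\psi+\psi_0\|$, where
$$\psi=c_j(u)\xi_i-c_i(u)\xi_j$$
and $\psi_0$ is independent of $m$. Since $r$ is large, Lemma 4 applies with $\varepsilon=C/r$. It yields $q\le8/\delta$ with
$$\|q\psi\|\ll\frac1{r\delta H}=\frac1{\delta N}.$$
For $v$ on this progression and $\beta\in\Omega_v$, we also have $\|\ell_{ij}(v)\beta-\psi\|\ll1/N$. Together these two bounds give (11), proving the claim.

Each $\ell_{ij}$ is a nonzero element of $\operatorname{span}(c_i,c_j)$. The three planes $\operatorname{span}(c_i,c_j)$ have zero common intersection. So two of $\ell_{12},\ell_{13},\ell_{23}$ are linearly independent. Call them $\ell$ and $\ell'$, and put $w(v)=(\ell(v),\ell'(v))\in\mathbb Z^2$.

Remove from $\mathcal V$ the exceptions in the claim for $\ell$ and $\ell'$. Remove also those $v$ for which $|w(v)|<\delta H$ or $\gcd(w(v))>1/\delta$. Each value of $w$ has $O(H)$ preimages in $\mathcal B$, so the second removal discards
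$$\ll H\Big(\delta^2H^2+\sum_{D>1/\delta}\frac{H^2}{D^2}\Big)\ll\delta H^3$$
vectors. To prove (10), it suffices to show that nothing remains.

Suppose that $v$ remains, and take $\beta\in\Omega_v$. Let $q,q'$ be given by the claim for $\ell,\ell'$, and put
$$w^*=(q\ell(v),\,q'\ell'(v)),\qquad D=\gcd(w^*).$$
Then
$$\delta H\le|w^*|\ll H/\delta,\qquad D\le qq'\gcd(w(v))\ll\delta^{-3}=r .$$
By (11), both coordinates of $\beta w^*$ lie within $\varepsilon=C'/(\delta N)$ of integers, where $C'=C'(A)$. Moreover $\varepsilon|w^*|\ll\delta^{-2}r^{-1}=r^{-1/3}$, so Lemma 6(c) applies. It gives
$$N^2\|D\beta\|\le\frac{N^2\varepsilon D}{|w^*|}\ll r\delta^{-5}=r^{8/3}.$$
Thus $h(\beta)\ll r^{8/3}$. But $\beta\in\mathfrak n$ means $h(\beta)>r^3$, which is a contradiction for large $r$. This proves (10) and the proposition. ∎

## 5. Prime solutions

### Proof of Theorem 1

Take every $g_j$ to be $\Lambda1_{[N]}$, or its restriction to primes. The sum to be evaluated is $\int_{\mathbb T}S(\alpha)e(-\alpha t)\,d\alpha$. Put $R=L^B$, where $B$ is large in terms of $n$ and $K$. We may assume that $N$ is large. Implied constants may now depend on $P$ and $K$.

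**Minor arcs.** Let $\rho=\operatorname{rank}A\ge7$. Being symmetric, $A$ has a nonsingular principal $\rho\times\rho$ submatrix $A'$. Fix the other $n-\rho$ variables. In the remaining variables, $P$ is a constant plus $\frac12x^TA'x+b'\cdot x$, where $b'\in\mathbb Z^\rho$ depends on the fixed values.

If $A'$ is not diagonal, apply Theorem 3 to the weights $g_j/L$. The bound is uniform in $b'$, so summing over the fixed variables gives
$$\int_{\mathfrak m(R)}|S|\ll N^{n-2}L^{n+1}R^{-1/336}\ll N^{n-2}L^{-K}.$$

If $A'$ is diagonal, the sum over the remaining variables is a product of $\rho$ one-variable sums. We use the classical estimate of Vinogradov and Hua (see [H2, Theorem 10], and [Z, Lemma 4.3] for this form). For any fixed nonzero integer $a$ and any $K'>0$, if $B$ is large enough in terms of $K'$, then
$$\sup_{\alpha\in\mathfrak m(L^B)}\ \sup_{\xi\in\mathbb T}\Big|\sum_{x\le N}\Lambda(x)e(a\alpha x^2+\xi x)\Big|\ll_{a,B} NL^{-K'}.$$
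Removing proper prime powers changes the sum by $O(N^{1/2})$.

Apply this estimate to one of the $\rho$ factors. By Lemma 8, applied to $A'$ and a singleton $J$, each factor has fourth moment $O(N^2L^5)$. Use Hölder's inequality on four further factors, and bound the rest trivially. This gives $\int_{\mathfrak m(R)}|S|\ll N^{n-2}L^{n+1-K'}$, which suffices with $K'=K+n+1$.

**Major arcs.** This part is standard (compare [Z, §3]). We first show that
$$T(q,a)\ll q^{-3}\quad\text{for }(a,q)=1,\qquad\qquad\mathcal I(\lambda)\ll(1+|\lambda|)^{-3}. \tag{12}$$
For any $m\in\mathbb Z^n$, differencing gives
$$\Big|\sum_{x\bmod q}e\Big(\frac{aQ(x)+m\cdot x}q\Big)\Big|^2\le q^n\,\#\{v\bmod q:Av\equiv0\}\ll q^{2n-7}.$$
The identity
$$1_{(x,q)=1}=\sum_{D\mid q}\frac{\mu(D)}D\sum_{l\bmod D}e(lx/D)$$
expresses coprimality through additive characters, with coefficients of total modulus $2^{\omega(q)}$. Hence $T(q,a)\ll_\epsilon q^{-7/2+\epsilon}$. Similarly, for $|\lambda|\ge2$,
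$$|\mathcal I(\lambda)|^2\le\int_{[-1,1]^n}\prod_{j=1}^n\min\big(1,|\lambda(Av)_j|^{-1}\big)\,dv\ll\Big(\frac{\log|\lambda|}{|\lambda|}\Big)^7.$$
This proves (12), and with it the absolute convergence of $\mathfrak S$ and $\mathfrak J$.

The complement of $\mathfrak m(R)$ is the disjoint union of the arcs
$$\alpha=\frac aq+\frac\lambda{N^2},\qquad q\le R,\quad a\in(\mathbb Z/q\mathbb Z)^\times,\quad|\lambda|\le R/q .$$
On such an arc, $\alpha P(x)=aP(x)/q+\lambda Q(x/N)+O(R/N)$. The Siegel–Walfisz theorem and partial summation in each variable give
$$S(\alpha)=N^n\,T(q,a)\,\mathcal I(\lambda)+O\big(N^n\exp(-c\sqrt L)\big)$$
for some $c>0$. The major arcs have total measure $O(R^2/N^2)$. Up to an acceptable error, they therefore contribute
$$N^{n-2}\sum_{q\le R}\ \sum_{a\in(\mathbb Z/q\mathbb Z)^\times}T(q,a)e(-at/q)\int_{|\lambda|\le R/q}\mathcal I(\lambda)e(-\lambda t/N^2)\,d\lambda .$$
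By (12), completing the integrals and then the sum costs
$$\ll N^{n-2}\Big(\sum_{q\le R}q^{-2}(q/R)^2+\sum_{q>R}q^{-2}\Big)\ll N^{n-2}/R,$$
uniformly in $t$. This proves Theorem 1. ∎

### Proof of Corollary 2

By multiplicativity, $\mathfrak S(t)=\prod_p\sigma_p(t)$, where
$$\sigma_p(t)=\lim_{m\to\infty}\frac{p^m}{\varphi(p^m)^n}\,\#\big\{x\in((\mathbb Z/p^m\mathbb Z)^\times)^n:Q(x)\equiv t\bmod p^m\big\}.$$
By (12), $\sigma_p(t)=1+O(p^{-2})$ uniformly in $t$. At any $x\in(\mathbb Z_p^\times)^n$, some coordinate of the gradient $Ax$ has $p$-adic valuation at most that of $\det A$. So Hensel's lemma gives a positive lower bound for each $\sigma_p(t)$, uniform over admissible $t$. Hence $\mathfrak S(t)\gg1$ for admissible $t$.

By Fourier inversion, $\mathfrak J$ is the continuous density of the image under $Q$ of Lebesgue measure on $[0,1]^n$. If $x_0\in(0,1)^n$, then $Ax_0\ne0$, so the implicit function theorem gives $\mathfrak J(Q(x_0))>0$.

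For (b), let $\tau=Q(\frac12,\dots,\frac12)$ and $N=\lceil\sqrt{t/\tau}\,\rceil$. As $t\to\infty$ we have $\mathfrak J(t/N^2)\to\mathfrak J(\tau)>0$. Theorem 1 then gives a solution in primes.

For (a), scaling the given real zero into $(0,1)^n$ shows that $\mathfrak J(0)>0$. So for large $N$ there are $\gg N^{n-2}L^{-n}$ prime solutions in $[N]^n$. Suppose they are not Zariski dense. The quadric is irreducible, so each component of their closure has dimension at most $n-2$. A linear component has dimension at most $n/2\le n-3$, because $Q$ is nonsingular and vanishes on its direction space.

Pila [Pi] proved that an irreducible affine variety of dimension $m\ge1$ and degree $D$ has $O_{n,D,\epsilon}(N^{m-1+1/D+\epsilon})$ points in $[N]^n$. So the closure contains only $O(N^{n-5/2+\epsilon})$ such points, a contradiction. ∎

**Remark.** Ranks 5 and 6 remain open in general. For a generic form in six variables, a split with $|I|=2$ has $k(I)=d(J)=2$, and Lemmas 7 and 8 give $\int_{\mathbb T}|S|\ll N^4L$. The analogue of Proposition 11 is then false for general weights, because the diagonal $v=0$ already contributes about $N^{-2}$ to $\Psi_J$.
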